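\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Si}{Si}

\numberwithin{equation}{section}

\title[Overturning for the 3D Muskat problem]{Overturning for the 3D Muskat problem with monotone data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monotone interfaces never overturn in the 2D Muskat problem, however steep they are. We prove that this fails in 3D. For every sufficiently large $p\in\R^2$ there is an explicit analytic initial interface, with gradient everywhere within $4|p|^{55/56}$ of $p$, whose slope blows up in finite time. In particular, no bound on the oscillation of the normal, and no restriction of the gradient to an open cone, guarantees global regularity. In the other direction, we prove global existence for monotone data with arbitrarily large transverse slope when the longitudinal slope is close enough to a large constant. Both results come from writing the interface as a graph over a vertical plane.
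\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem \cite{Muskat} describes two incompressible, immiscible fluids moving through a porous medium under gravity. Suppose that the fluids have the same viscosity, and that the heavier one fills the region $x_3<f(t,x)$, $x=(x_1,x_2)\in\R^2$. After normalizing the physical constants, the interface solves
\begin{equation}\label{e:f}
f_t(t,x)=\frac1{2\pi}\,\mathrm{p.v.}\int\limits_{\R^2}\frac{\delta_hf(t,x)-h\cdot\nabla f(t,x)}{\left(\delta_hf(t,x)^2+|h|^2\right)^{3/2}}\,dh,
\end{equation}
where $\delta_hf(t,x)=f(t,x+h)-f(t,x)$ (see \cite{CG}, \cite{Cameron3D}). Functions of $x_1$ alone give the 2D problem. The equation is parabolic while the slope is finite, but it degenerates as the interface becomes vertical. In \cite{Turning} it was shown that a smooth graph can reach a vertical tangent in finite time and overturn (see also \cite{Shift}). A basic question is which conditions on $\nabla f_0$ rule this out.

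In 2D there is a good answer. The slope obeys the maximum principle when $\|f_0'\|_{L^\infty}<1$ \cite{CCGS}, and also when $f_0$ is monotone with any slope \cite{DLL}. Cameron \cite{Cameron} unified these two cases and proved that there is a global classical solution whenever
\begin{equation}\label{e:beta}
(\sup f_0')(\sup -f_0')<1 .
\end{equation}
This says that the normal to the interface oscillates by less than $\pi/2$. How close the interface comes to being vertical plays no role.

In 3D, global solutions are known for $\nabla f_0$ of medium size in the Wiener algebra \cite{CCGRS}, for $\|\nabla f_0\|_{L^\infty}<5^{-1/2}$ \cite{Cameron3D}, and for data which are small in $\dot H^2$ \cite{GL}. The local theory of \cite{Large} shows the same gap between the dimensions. In 2D it needs only a localized form of \eqref{e:beta}, while in higher dimensions it needs the oscillation of $\nabla f_0$ at small scales to lie below a fixed small constant. No 3D counterpart of the monotone theory, or of \eqref{e:beta} for large slopes, seems to be known. Our main result is that there is none.

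Throughout, the data are the sum of a linear function and a smooth function which is periodic with respect to some lattice. A \emph{smooth solution} is a smooth function of $(t,x)$ of the same form, with the same linear part and lattice, which solves \eqref{e:f}. Smooth solutions are unique (see the appendix).

\begin{theorem}\label{t:main}
Let $\eps>0$ be sufficiently small, and let $L\geq\eps^{-56}$. The surface
\begin{equation}\label{e:data}
Lx_1=x_3+\eps^{-5}\sin(\eps^6x_3)+\eps^{-42}\cos x_2
\end{equation}
is the graph of a real analytic function $f_0$ such that $f_0-Lx_1$ is periodic and
\begin{equation}\label{e:box}
|\partial_1f_0-L|\leq2\eps L,\qquad|\partial_2f_0|\leq2\eps^{-42}.
\end{equation}
There is a time $T_*<\infty$ such that \eqref{e:f} has a smooth solution on $[0,T_*)$ with initial data $f_0$, and
\begin{equation}
\lim_{t\to T_*-}\|\partial_1f(t,\cdot)\|_{L^\infty}=\infty .
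\end{equation}
The interface continues past $T_*$ as an analytic surface, and at a later time the heavier fluid lies above the lighter one on part of it.
\end{theorem}

Taking $\eps=L^{-1/56}$ and rotating about the vertical axis gives the following.

\begin{corollary}\label{c:cone}
For every sufficiently large $p\in\R^2$ there are analytic data with
\begin{equation}
\|\nabla f_0-p\|_{L^\infty}\leq4|p|^{55/56}
\end{equation}
which overturn in finite time. In particular, every cone in $\R^2$ with nonempty interior contains the range of the gradient of data which overturn. The unit normal of these data can be taken uniformly as close to a constant vector as we like.
\end{corollary}

So an interface can be increasing in every direction of almost a half plane, with slope constant to within one percent, and still overturn. This is a purely three dimensional effect, since the 2D examples of \cite{Turning} necessarily violate \eqref{e:beta}.

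Notice that the bound on the transverse slope $\partial_2f_0$ in \eqref{e:box} does not depend on $L$. Up to the size of the constant this is the best possible, because of the following observation.

\begin{proposition}\label{p:max}
Let $L>0$, and suppose that $|\partial_1f_0-L|\leq L/10$ and $|\partial_2f_0|\leq1/10$. Then a smooth solution satisfies the same bounds for as long as it exists.
\end{proposition}

This is the kernel positivity argument of \cite{CCGRS}, \cite{Cameron3D}, applied near a tilted plane. For large transverse slopes Theorem \ref{t:main} shows that there is no such maximum principle. We can still prove global existence in that range if the longitudinal slope is close enough to constant. Write $\|w\|_A=\sum_k|\hat w(k)|$ for the Wiener norm of a periodic function or vector field. As used below it is invariant under the scaling of \eqref{e:f}, and it does not depend on the size of the period.

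\begin{theorem}\label{t:global}
Let $M>0$ and $L\geq11(1+M)^{3/2}$. Let $u_0$ be real analytic and periodic, with
\begin{equation}\label{e:globalassumption}
\|\nabla u_0\|_A<M,\qquad\|\partial_{x_3}u_0\|_A<\tfrac1{10}e^{-5M},
\end{equation}
and let $f_0$ be the function whose graph is $Lx_1=x_3+u_0(x_2,x_3)$. Then \eqref{e:f} has a global smooth solution with initial data $f_0$, and $\nabla f(t,\cdot)\to(L,0)$ uniformly at an exponential rate.

In particular, if $\varphi$ is any real analytic periodic function, then the solution with initial data $Lx_1+\varphi(x)$ is global for all sufficiently large $L$.
\end{theorem}

By Theorem \ref{t:main}, the second bound in \eqref{e:globalassumption} cannot be replaced by $CM^{-1/42}$ for large $C$. We have not tried to optimize any exponents, and we do not determine the sharp threshold between the two theorems. Our singularities are all blow-ups of the slope. We do not decide whether a solution can become singular while its slope stays bounded, the question left open by the continuation criterion of \cite{CGSV}.

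The mechanism behind Theorem \ref{t:main} has a simple heuristic description. Write the interface as $x_1=g(t,y,z)$, where $(y,z)=(x_2,x_3)$. It is a graph over the horizontal plane as long as the tilt $g_z$ is positive. On a nearly vertical plane, a corrugation $\cos y$ decays at a rate equal to the tilt. If the tilt varies slowly with height, we therefore expect
\begin{equation}\label{e:heuristic}
g\approx\bar g(z)+\alpha e^{-t\bar g'(z)}\cos y,\qquad g_z\approx\bar g'(z)-\alpha t\,\bar g''(z)e^{-t\bar g'(z)}\cos y .
\end{equation}
The grooves fill in at different rates at different heights, and this tilts their floors. The effect is proportional to their depth $\alpha$, which can be much larger than $\bar g'$. So a very small variation of the tilt is enough to make $g_z$ negative.

To make this rigorous we have to follow the solution through the loss of parabolicity, so as in \cite{Turning} we work with analytic functions. Rather than starting from a vertical tangent and solving backwards, we solve forwards from explicit data, as a perturbation of a stationary vertical cylinder. The time needed is much longer than the one given by the Cauchy--Kovalevskaya theorem. What allows us to reach it with only polynomial losses is that the linearized operator is conjugate to a skew-adjoint one.

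The paper is organized as follows. In Section 2 we derive the equation for $g$, and in Section 3 we expand it into multilinear operators which are bounded on the Wiener algebra. Section 4 studies the linearization around a vertical cylinder and contains the main estimates. We prove Theorem \ref{t:main} in Section 5 and Theorem \ref{t:global} in Section 6. The appendix proves uniqueness and Proposition \ref{p:max}.

\section{Equation for the Inverse Function}

Let $\xi=(y,z)$. For a function $g(t,\xi)$, consider the equation
\begin{equation}\label{e:g}
g_t(\xi)=\frac1{2\pi}\lim_{R\to\infty}\int\limits_{|h|<R}\frac{\delta_hg(\xi)-h\cdot\nabla g(\xi)}{\left(\delta_hg(\xi)^2+|h|^2\right)^{3/2}}\;g_z(\xi+h)\,dh .
\end{equation}
Both \eqref{e:f} and \eqref{e:g} say that the interface moves with normal velocity
\[
\frac1{2\pi}\,\mathrm{p.v.}\int\frac{n(X)\cdot(X'-X)}{|X'-X|^3}\,n_3(X')\,dS(X'),
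\]
where $n$ is the normal pointing into the lighter fluid. Thus \eqref{e:g} is the Muskat problem with the heavier fluid in $\{x_1>g\}$, whatever the sign of $g_z$. We check the equivalence directly.

\begin{lemma}\label{l:inverse}
Let $g$ be a smooth solution of \eqref{e:g} with $g-z/L$ periodic and $g_z>0$. Define $f$ by $f(t,g(t,y,z),y)=z$. Then $f-Lx_1$ is periodic, $f$ is a smooth solution of \eqref{e:f}, and
\begin{equation}\label{e:inverse}
\partial_1f=\frac1{g_z},\qquad\partial_2f=-\frac{g_y}{g_z},\qquad f_t=-\frac{g_t}{g_z}.
\end{equation}
\end{lemma}

\begin{proof}
The formulas \eqref{e:inverse} are the chain rule. If $(\gamma_1,\gamma_2)$ is a period of $g-z/L$, then $(\gamma_2/L,\gamma_1)$ is a period of $f-Lx_1$.

Fix $\xi$, let $x=(g(\xi),y)$, and change variables by $k=(\delta_hg(\xi),h_1)$. Then $\delta_kf(x)=h_2$ and $|dk|=g_z(\xi+h)|dh|$. Also
\[
\delta_kf^2+|k|^2=\delta_hg^2+|h|^2,\qquad\delta_kf-k\cdot\nabla f=-\frac{\delta_hg-h\cdot\nabla g}{g_z(\xi)} .
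\]
This turns \eqref{e:g} into \eqref{e:f}, except for the truncation at infinity. The image of $\{|h|<R\}$ differs from the ellipse $\{L^2k_1^2+k_2^2<R^2\}$ by a layer of bounded thickness. For large $k$, the integrand of \eqref{e:f} is an odd function homogeneous of degree $-2$, plus $O(|k|^{-3})$. So the layer contributes $O(1/R)$, and ellipses give the same principal value as discs.
\end{proof}

\section{Bounds on the Nonlinearity}

We now expand \eqref{e:g} in powers of $\nabla g$, in the manner of \cite{CCGS}, \cite{CCGRS}. Use polar coordinates $h=re$, where $e=(\cos\theta,\sin\theta)$, $\theta\in(0,\pi)$ and $r\in\R$. For a periodic vector field $w$, let
\[
\bar w(\xi,r,e)=\int\limits_0^1e\cdot w(\xi+sre)\,ds,
\]
so that $\delta_hg=r\,\overline{\nabla g}$. For smooth periodic vector fields $w^0,\dots,w^{2j}$ and a smooth periodic scalar $V$, define
\begin{equation}\label{e:Tj}
T_j(w^0,\dots,w^{2j};V)(\xi)=\frac1{2\pi}\lim_{R\to\infty}\int\limits_0^\pi\int\limits_{-R}^R\left(\bar w^0-e\cdot w^0(\xi)\right)\prod_{i=1}^{2j}\bar w^i\;V(\xi+re)\,\frac{dr}r\,d\theta .
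\end{equation}
Note that $T_j$ vanishes when $w^0$ is constant.

\begin{lemma}\label{l:symbol}
If $w^i=\alpha_ie^{ik_i\cdot\xi}$ and $V=e^{il\cdot\xi}$, then $T_j=\sigma e^{i(k_0+\dots+k_{2j}+l)\cdot\xi}$ with $|\sigma|\leq4\prod_i|\alpha_i|$. The same bound holds before taking the limit in $R$.
\end{lemma}

\begin{proof}
The integral in $r$ is $\prod_i(e\cdot\alpha_i)$ times the output exponential, times the average over $s\in[0,1]^{2j+1}$ of
\[
\int\limits_{-R}^R\frac{e^{irP}-e^{irQ}}r\,dr=2i\left(\Si(RP)-\Si(RQ)\right).
\]
Here $Q=e\cdot(l+\sum_{i\geq1}s_ik_i)$, $P=Q+s_0\,e\cdot k_0$, and $\Si$ is the sine integral. Since $|\Si|\leq2$ and $\Si(RP)\to\frac\pi2\sgn P$, the limit exists and the bound follows.
\end{proof}

Hence in any norm $\|w\|=\sum_k\varpi(k)|\hat w(k)|$ whose weight satisfies $1\leq\varpi(k+l)\leq\varpi(k)\varpi(l)$, we have
\begin{equation}\label{e:multilinear}
\|T_j(w^0,\dots,w^{2j};V)\|\leq4\,\|V\|\prod_{i=0}^{2j}\|w^i\| .
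\end{equation}
For $c>0$ define
\begin{equation}\label{e:N}
N_c(w)=\sum_{j\geq0}\binom{-3/2}{j}c^{2j}\,T_j(w,\dots,w;w_2),
\end{equation}
where $w_2$ is the $z$ component of $w$. By \eqref{e:multilinear}, $N_c$ is an analytic map on the ball $c\|w\|<1$. Expanding the denominator in \eqref{e:g} and using dominated convergence, we see that if $c\|\nabla H\|_A<1$, then
\begin{equation}\label{e:H}
g(t,\xi)=cH(ct,\xi)\ \text{ solves \eqref{e:g}}\qquad\text{if and only if}\qquad H_\tau=N_c(\nabla H).
\end{equation}

The quadratic term can be computed exactly.

\begin{lemma}\label{l:b}
We have $T_0(\nabla e^{ik\cdot\xi};e^{il\cdot\xi})=b(k,l)e^{i(k+l)\cdot\xi}$, where $b(k,0)=-|k|$ and
\begin{equation}\label{e:b}
b(k,l)=\frac{(k+l)\cdot l}{|l|}-|k+l|,\qquad l\neq0 .
\end{equation}
For $l\neq0$,
\begin{equation}\label{e:bbound}
|b(k,l)|\leq2|k|,\qquad|k+l|\,|b(k,l)|\leq\tfrac52|k|^2 .
\end{equation}
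\end{lemma}

\begin{proof}
By the proof of Lemma \ref{l:symbol},
\begin{align*}
b(k,l)&=-\frac12\int\limits_0^\pi\int\limits_0^1(e\cdot k)\Big(\sgn(e\cdot(l+sk))-\sgn(e\cdot l)\Big)\,ds\,d\theta\\
&=-\frac12\int\limits_0^\pi\Big(|e\cdot(k+l)|-|e\cdot l|-(e\cdot k)\sgn(e\cdot l)\Big)\,d\theta .
\end{align*}
For $l\neq0$ we have $\int_0^\pi(e\cdot k)\sgn(e\cdot l)\,d\theta=2k\cdot l/|l|$, and always $\int_0^\pi|e\cdot k|\,d\theta=2|k|$. This gives the formulas for $b$.

Now $-b=|k+l|-|l|-k\cdot l/|l|$ lies in $[0,2|k|]$. By concavity of the square root, $|k+l|\leq|l|+(2k\cdot l+|k|^2)/(2|l|)$, so also $|b|\leq|k|^2/(2|l|)$. Thus $(|k|+|l|)|b|\leq2|k|^2+|k|^2/2$.
\end{proof}

\section{The Linearized Equation}

Every function of $y$ alone is a stationary solution of \eqref{e:H}, since then $w_2=0$. We perturb the vertical cylinder $H=\cos y$. In this section and the next, $C$ is an absolute constant, $\eps$ is small, and
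\begin{equation}\label{e:parameters}
\nu=\eps^6,\qquad T=\frac4{\eps\nu}=4\eps^{-7}.
\end{equation}
All functions have frequencies $l=(l_1,l_2)\in\Z\times\nu\Z$. Define
\begin{equation}
\K V=T_0(\nabla\cos y;V).
\end{equation}
At $c=0$, a perturbation $\zeta$ of $\nabla H$ evolves to first order by $\zeta_\tau=\nabla\K\zeta_2$. In particular the tilt $V=\zeta_2$ solves the closed equation $V_\tau=\partial_z\K V$.

The operator $\K$ preserves $l_2$. For fixed $l_2\neq0$, it acts on the $y$ frequencies as a matrix $\K^{(l_2)}$. Write $l=(m,l_2)$ and $l'=(m',l_2)$. By Lemma \ref{l:b}, the entries vanish unless $|m'-m|=1$, and in that case
\begin{equation}\label{e:entries}
\K^{(l_2)}_{m'm}=\tfrac12b(l'-l,l)=-\frac{|l'|}2\left(1-\frac{l\cdot l'}{|l||l'|}\right),\qquad|\K^{(l_2)}_{m'm}|\leq1 .
\end{equation}

The bound by $1$ only shows that the linear flow grows at most like $e^{2|l_2|\tau}$, which is exponentially large in $1/\eps$ at time $T$. But the bracket in \eqref{e:entries} is symmetric in $l$ and $l'$. This is an instance of Plemelj's symmetrization of the double layer potential, and we combine it with the weight argument of Combes and Thomas \cite{CT}.

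\begin{lemma}\label{l:group}
For $l_2\in\nu\Z\setminus\{0\}$, $\tau\geq0$ and $0<\lambda\leq1$,
\begin{equation}\label{e:group}
\Big|\big(e^{i\tau l_2\K^{(l_2)}}\big)_{m'm}\Big|\leq\left(1+\frac{|m'-m|}\nu\right)^{1/2}e^{-\lambda|m'-m|+3\lambda|l_2|\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Let $J_{m'm}=|l'|^{-1/2}\,\K^{(l_2)}_{m'm}\,|l|^{1/2}$. By \eqref{e:entries}, $J$ is real and symmetric, it is supported on $|m'-m|=1$, and $J_{m'm}^2=\K^{(l_2)}_{m'm}\K^{(l_2)}_{mm'}\leq1$.

The matrix $J^\pm$ with entries $e^{\pm\lambda(m'-m)}J_{m'm}$ equals $J\cosh\lambda\pm J'\sinh\lambda$, where $J'_{m'm}=(m'-m)J_{m'm}$ has norm at most $2$ on $\ell^2(\Z)$. Since $iJ$ is skew-adjoint,
\[
\|e^{i\tau l_2J^\pm}\|_{\ell^2\to\ell^2}\leq e^{2|l_2|\tau\sinh\lambda}\leq e^{3\lambda|l_2|\tau}.
\]
Expanding the exponentials in power series, we find
\[
\big(e^{i\tau l_2\K^{(l_2)}}\big)_{m'm}=\left(\frac{|l'|}{|l|}\right)^{1/2}e^{\mp\lambda(m'-m)}\big(e^{i\tau l_2J^\pm}\big)_{m'm}.
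\]
Choose the sign to be that of $m'-m$, and use $|l'|\leq|l|+|m'-m|$ and $|l|\geq\nu$.
\end{proof}

We will always take $\lambda=3\eps$, and we will use that
\begin{equation}\label{e:sum}
\sum_{j\in\Z}\left(1+\frac{|j|}\nu\right)^{1/2}e^{-\eps|j|}\leq C\nu^{-1/2}\eps^{-3/2}=C\eps^{-9/2}.
\end{equation}

Next we choose a space in which to solve the nonlinear equation. Define the weight
\begin{equation}
\varpi(\tau,l)=\exp\Big(\eps\big(2-\tfrac\tau T\big)\big(|l_1|+10T|l_2|\big)\Big),\qquad0\leq\tau\leq T .
\end{equation}
Let $X$ be the Banach space of functions, or vector fields, whose Fourier coefficients are continuous on $[0,T]$ and satisfy
\begin{equation}
\|\zeta\|_X=\sum_l\,\sup_{0\leq\tau\leq T}\varpi(\tau,l)\,|\hat\zeta(\tau,l)|<\infty .
\end{equation}
Norms of this kind were used for vortex sheets in \cite{DR}. For each $\tau$ the weight is submultiplicative in $l$, so Lemma \ref{l:symbol} shows that \eqref{e:multilinear} holds in $X$. Also $\|\nabla\cos y\|_X=e^{2\eps}\leq2$, and so $\|\K V\|_X\leq8\|V\|_X$.

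\begin{lemma}\label{l:linear}
Let $V_0(\xi)$ and $E(\tau,\xi)$ belong to $X$. Then the problem
\begin{equation}\label{e:linear}
\zeta_\tau=\nabla(\K\zeta_2+E),\qquad\zeta(0)=(0,V_0),
\end{equation}
has a solution, depending linearly on $(V_0,E)$, with
\begin{equation}\label{e:linearbound}
\|\zeta\|_X\leq C\eps^{-27/2}\left(\|V_0\|_X+\|E\|_X\right).
\end{equation}
\end{lemma}

\begin{proof}
We begin with $V=\zeta_2$. Its modes with $l_2=0$ are constant in time. For $l_2\neq0$ we use Duhamel's formula
\[
\hat V(\tau,\cdot,l_2)=e^{i\tau l_2\K^{(l_2)}}\hat V_0(\cdot,l_2)+\int\limits_0^\tau e^{i(\tau-\tau')l_2\K^{(l_2)}}\,il_2\hat E(\tau',\cdot,l_2)\,d\tau' .
\]
For $\tau'\leq\tau$, the definition of the weight gives
\[
\varpi(\tau,l')\leq e^{2\eps|m'-m|}\,e^{-10\eps|l_2|(\tau-\tau')}\,\varpi(\tau',l).
\]
Combining this with Lemma \ref{l:group} for $\lambda=3\eps$,
\[
\varpi(\tau,l')\Big|\big(e^{i(\tau-\tau')l_2\K^{(l_2)}}\big)_{m'm}\Big|\leq\left(1+\frac{|m'-m|}\nu\right)^{1/2}e^{-\eps|m'-m|}\,e^{-\eps|l_2|(\tau-\tau')}\,\varpi(\tau',l).
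\]
We have $\int_0^\tau|l_2|e^{-\eps|l_2|(\tau-\tau')}d\tau'\leq1/\eps$. Taking the supremum in $\tau$ and then summing with \eqref{e:sum}, we get
\[
\|V\|_X\leq C\eps^{-9/2}\|V_0\|_X+C\eps^{-11/2}\|E\|_X .
\]

The other component is $\zeta_1=\int_0^\tau\partial_y(\K V+E)\,d\tau'$. Since $\varpi(\tau,l)\leq e^{-\eps|l_1|(\tau-\tau')/T}\varpi(\tau',l)$,
\[
\|\zeta_1\|_X\leq\frac T\eps\,\|\K V+E\|_X\leq4\eps^{-8}\left(8\|V\|_X+\|E\|_X\right).
\]
Together these give \eqref{e:linearbound}.
\end{proof}

We can now show that the linear flow follows the prediction \eqref{e:heuristic}, and that it changes the sign of the tilt.

\begin{lemma}\label{l:growth}
Let $\zeta^{\mathrm{lin}}$ be the solution of \eqref{e:linear} with $E=0$ and $V_0=1+\eps\cos\nu z$. Then $\|\zeta^{\mathrm{lin}}\|_X\leq C\eps^{-27/2}$, and for $0\leq\tau\leq T$,
\begin{equation}\label{e:growth}
\big|\zeta_2^{\mathrm{lin}}-\left(1+\eps\cos\nu z+\eps\nu\tau\cos y\sin\nu z\right)\big|\leq C\eps^{1/2}.
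\end{equation}
\end{lemma}

\begin{proof}
Since $\eps\nu T=4$, we have $\|V_0\|_X=1+\eps e^{80}\leq C$. So the first claim follows from Lemma \ref{l:linear}.

For the second, write $\zeta_2^{\mathrm{lin}}=1+\eps\operatorname{Re}(e^{i\nu z}\psi(\tau,y))$, where
\[
\psi_\tau=i\nu\K^{(\nu)}\psi,\qquad\psi(0)=1 .
\]
Let $e_1=(1,0)$. By \eqref{e:b},
\begin{align*}
b(\pm e_1,(0,\nu))&=\nu-\sqrt{1+\nu^2},\\
b(\pm e_1,(\mp1,\nu))&=\frac{\nu^2}{\sqrt{1+\nu^2}}-\nu,\\
b(\pm e_1,(\pm1,\nu))&=\frac{2+\nu^2}{\sqrt{1+\nu^2}}-\sqrt{4+\nu^2}.
\end{align*}
The first of these is within $\nu$ of $-1$, and the other two are at most $\nu$ in absolute value. Hence
\[
\|\K^{(\nu)}1+\cos y\|_A\leq\nu,\qquad\|\K^{(\nu)}\cos y\|_A\leq\nu .
\]
It follows that $\tilde\psi=1-i\nu\tau\cos y$ is an approximate solution:
\[
\|\tilde\psi_\tau-i\nu\K^{(\nu)}\tilde\psi\|_A\leq\nu^2(1+\nu T)\leq5\eps^{11}.
\]
By Lemma \ref{l:group} and \eqref{e:sum}, the norm of $e^{i\tau\nu\K^{(\nu)}}$ on the Wiener algebra is at most $Ce^{9\eps\nu T}\eps^{-9/2}\leq C\eps^{-9/2}$ for $\tau\leq T$. Thus Duhamel's formula gives
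\[
\|\psi-\tilde\psi\|_A\leq CT\eps^{-9/2}\eps^{11}\leq C\eps^{-1/2}.
\]
Finally, $\operatorname{Re}(e^{i\nu z}\tilde\psi)=\cos\nu z+\nu\tau\cos y\sin\nu z$, which proves \eqref{e:growth}.
\end{proof}

\section{Overturning}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let
\begin{equation}
\mu=\eps^{42},\qquad c=\frac1{\mu L}\leq\eps^{14},\qquad H_0=\cos y+\mu\left(z+\frac\eps\nu\sin\nu z\right).
\end{equation}
The surface \eqref{e:data} is $x_1=g_0(y,z)$ with $g_0=cH_0$. We have $\partial_zg_0=(1+\eps\cos\nu z)/L$ and $|\partial_yg_0|\leq\eps^{-42}/L$. So the surface is the graph of an analytic function $f_0$, and \eqref{e:box} follows from \eqref{e:inverse}.

We look for a solution of $H_\tau=N_c(\nabla H)$ on $[0,T]$ with
\[
\nabla H=w=\nabla\cos y+\mu\zeta .
\]
Since $w_2=\mu\zeta_2$, we have $N_c(w)=\mu(\K\zeta_2+E(\zeta))$, where
\begin{equation}\label{e:E}
E(\zeta)=\mu\,T_0(\zeta;\zeta_2)+\sum_{j\geq1}\binom{-3/2}{j}c^{2j}\,T_j(w,\dots,w;\zeta_2).
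\end{equation}
So we need $\zeta$ to solve \eqref{e:linear} with $V_0=1+\eps\cos\nu z$ and $E=E(\zeta)$. That is,
\begin{equation}\label{e:fixed}
\zeta=\zeta^{\mathrm{lin}}+\mathcal S\,E(\zeta),
\end{equation}
where $\mathcal S$ is the solution operator of Lemma \ref{l:linear} with $V_0=0$.

Let $\mathcal B$ be the closed set of real vector fields with $\|\zeta\|_X\leq\eps^{-14}$. On $\mathcal B$ we have $\|w\|_X\leq3$. By \eqref{e:multilinear}, for $\zeta,\zeta'\in\mathcal B$,
\begin{align*}
\|E(\zeta)\|_X&\leq4\mu\eps^{-28}+Cc^2\eps^{-14}\leq C\eps^{14},\\
\|E(\zeta)-E(\zeta')\|_X&\leq C(\mu\eps^{-14}+c^2)\|\zeta-\zeta'\|_X\leq C\eps^{28}\|\zeta-\zeta'\|_X .
\end{align*}
Both $\|\mathcal S\|$ and $\|\zeta^{\mathrm{lin}}\|_X$ are at most $C\eps^{-27/2}$. Hence for small $\eps$, the right side of \eqref{e:fixed} is a contraction of $\mathcal B$. Its fixed point satisfies
\begin{equation}\label{e:close}
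\|\zeta-\zeta^{\mathrm{lin}}\|_X\leq C\eps^{1/2}.
\end{equation}

Now define $H=H_0+\int_0^\tau N_c(w)\,d\tau'$. Then $\nabla H=w$, so $H_\tau=N_c(\nabla H)$. The field $w$ is continuous in time with values in the Wiener algebra with weight $e^{\eps|l|}$, so $H$ is real analytic in $\xi$. Since $N_c$ is analytic on that algebra and on those with smaller exponential weights, differentiating the equation repeatedly shows that $H$ is smooth in $\tau$. By \eqref{e:H}, $g(t)=cH(ct)$ is a smooth solution of \eqref{e:g} on $[0,T/c]$, and
\[
g_z=\zeta_2/L .
\]

At $\tau=T$, $y=0$ and $z=-\pi/(2\nu)$, the estimates \eqref{e:growth} and \eqref{e:close} give
\[
\zeta_2\leq1-\eps\nu T+C\eps^{1/2}=-3+C\eps^{1/2}<0 .
\]
So at time $T/c$ there is an open set where $g_z<0$, and there the heavier fluid is on top. Since $g_z>0$ initially, there is a first time $T_*\in(0,T/c)$ at which $\min g_z=0$. By Lemma \ref{l:inverse}, the inverse function $f$ is a smooth solution of \eqref{e:f} on $[0,T_*)$, and
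\[
\|\partial_1f(t,\cdot)\|_{L^\infty}=\frac1{\min g_z(t,\cdot)}\to\infty\qquad\text{as }t\to T_*- .\qedhere
\]
\end{proof}

\section{Global Existence}

The second inequality in \eqref{e:bbound} says that the quadratic term puts no derivative on the tilt. This is what allows the transverse slope to be large in Theorem \ref{t:global}.

\begin{proof}[Proof of Theorem \ref{t:global}]
We take $c=1/L$ in \eqref{e:H}, and write $H=z+u$, $v=u_z$ and $w=(0,1)+\nabla u$. By Lemma \ref{l:b}, the equation becomes
\begin{equation}\label{e:u}
u_\tau+(-\Delta)^{1/2}u=T_0(\nabla u;v)+\mathcal R,
\end{equation}
where $\mathcal R$ is the sum of the terms with $j\geq1$ in \eqref{e:N}. Define
\[
|u|_s=\sum_k|k|^se^{\rho|k|}|\hat u(k)| .
\]
Since $u_0$ is analytic and the inequalities \eqref{e:globalassumption} are strict, we can fix $\rho>0$ so small that $|u_0|_1<M$ and $|\partial_zu_0|_0<\frac1{10}e^{-5M}$.

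We first prove a priori estimates. Suppose that on some time interval starting at $0$,
\begin{equation}\label{e:bootstrap}
|u|_1\leq M,\qquad|v|_0\leq\tfrac1{10}.
\end{equation}
As $v$ has mean zero, \eqref{e:bbound} gives
\begin{equation}
|\partial_zT_0(\nabla u;v)|_0\leq|T_0(\nabla u;v)|_1\leq\tfrac52|u|_2|v|_0 .
\end{equation}
For the remainder we use Lemma \ref{l:symbol}, distributing the derivative over the $2j+2$ arguments of $T_j$. Since $|w|_0\leq1+M$ and $c^2(1+M)^3\leq1/121$,
\[
\sum_{j\geq1}4(2j+2)\left|\binom{-3/2}{j}\right|c^{2j}(1+M)^{2j+1}\leq28c^2(1+M)^3\leq\tfrac14 .
\]
Also $|w|_1=|u|_2$ and $|\partial_zw|_0=|v|_1$. Hence
\begin{equation}
|\mathcal R|_1\leq\tfrac14|u|_2,\qquad|\partial_z\mathcal R|_0\leq\tfrac14|v|_1 .
\end{equation}
Putting these bounds into \eqref{e:u} and its $z$ derivative,
\begin{align}
\frac d{d\tau}|u|_1&\leq\left(-1+\tfrac52|v|_0+\tfrac14\right)|u|_2\leq-\tfrac12|u|_2,\label{e:ubound}\\
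\frac d{d\tau}|v|_0&\leq-\tfrac34|v|_1+\tfrac52|u|_2|v|_0 .\label{e:vbound}
\end{align}
By \eqref{e:ubound}, $|u|_1\leq|u_0|_1<M$ and $\int|u|_2\,d\tau\leq2M$. Then \eqref{e:vbound} gives $|v|_0\leq e^{5M}|\partial_zu_0|_0<1/10$. So both inequalities in \eqref{e:bootstrap} stay strict, and they cannot be lost. Moreover $|u|_2\geq k_*|u|_1$, where $k_*$ is the length of the shortest nonzero frequency, so
\begin{equation}\label{e:decay}
|u|_1\leq Me^{-k_*\tau/2}.
\end{equation}

To construct the solution, project \eqref{e:u} and the initial data onto the frequencies $|k|\leq K$. This is an ordinary differential equation, and the estimates above apply to it unchanged. Its solutions are therefore global, and they satisfy \eqref{e:bootstrap} and \eqref{e:decay}. By \eqref{e:multilinear}, $|u_\tau|_0$ is bounded uniformly in $K$ as well. So a subsequence converges, locally uniformly in time, in the Wiener algebra with weight $e^{\rho|k|/2}$. The limit solves \eqref{e:u}, and it is smooth for the same reason as in Section 5. Since $g_z=(1+v)/L\geq9/(10L)$, Lemma \ref{l:inverse} gives a global smooth solution of \eqref{e:f}. The convergence of $\nabla f$ follows from \eqref{e:decay} and \eqref{e:inverse}.

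Finally, let $f_0=Lx_1+\varphi(x)$. For large $L$ its graph is $Lx_1=x_3+u_0(x_2,x_3)$, with $u_0(y,z)=U(y,z/L)$ and $U$ defined by
\[
U(y,s)=-\varphi\left(s+U(y,s)/L,\;y\right).
\]
By the implicit function theorem, $U$ is analytic, it is periodic with respect to a lattice independent of $L$, and it is bounded in $C^4$ uniformly in $L$. Hence $\|\nabla u_0\|_A\leq C_\varphi$ and $\|\partial_zu_0\|_A\leq C_\varphi/L$. Taking $M=C_\varphi+1$, the assumptions of the theorem hold for all large $L$.
\end{proof}

\appendix

\section{Uniqueness and the Maximum Principle}

Both statements follow from the computation behind the comparison principle of \cite{Cameron3D}. Let $f^0,f^1$ be smooth solutions with the same linear part and lattice. Let $F=f^1-f^0$, which is periodic, and let $f^\theta=f^0+\theta F$. At a maximum point $x$ of $F(t,\cdot)$, the gradient $q=\nabla f^\theta(t,x)$ is the same for all $\theta$. Subtracting the two equations at that point gives
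\begin{equation}\label{e:difference}
F_t=\frac1{2\pi}\int\limits_{\R^2}\delta_hF\int\limits_0^1\frac{(\delta_hf^\theta)^2+|h|^2-3\,\delta_hf^\theta\,(\delta_hf^\theta-h\cdot q)}{\left((\delta_hf^\theta)^2+|h|^2\right)^{5/2}}\,d\theta\,dh .
\end{equation}
The inner integral is $O(|h|^{-3})$, and $-C\min\{|h|^2,1\}\leq\delta_hF\leq0$, so \eqref{e:difference} converges absolutely. The inner integral is nonnegative whenever
\begin{equation}\label{e:positive}
|\delta_hf^\theta-h\cdot q|\leq\tfrac13\left((\delta_hf^\theta)^2+|h|^2\right)^{1/2}\qquad\text{for all }\theta\in[0,1].
\end{equation}

On a compact time interval, Taylor's theorem gives \eqref{e:positive} for all $|h|$ below some fixed radius. Hence $F_t\leq C\|F\|_{L^\infty}$ at every maximum point. The same holds for $-F$, so Gronwall's inequality shows that smooth solutions are unique.

\begin{proof}[Proof of Proposition \ref{p:max}]
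Let $Q_a=\{q:|q_1-L|\leq aL,\ |q_2|\leq a\}$, and take $a=21/200$. Suppose that $\nabla f$ takes values in $Q_a$ on some time interval. Fix $k\in\R^2$, and apply \eqref{e:difference} with $f^0=f$ and $f^1=f(\cdot,\cdot+k)$. Since $Q_a$ is convex, $\delta_hf^\theta=h\cdot\bar q$ for some $\bar q\in Q_a$. Thus $(1-a)L|h_1|\leq|\delta_hf^\theta|+a|h_2|$, and
\[
|\delta_hf^\theta-h\cdot q|\leq2aL|h_1|+2a|h_2|\leq\frac{2a}{1-a}\left(|\delta_hf^\theta|+|h_2|\right).
\]
As $2\sqrt2\,a/(1-a)<1/3$, condition \eqref{e:positive} holds for every $h$. So $\max_x\delta_kf(t,x)$ is nonincreasing in time. Letting $k\to0$ along a ray, the maximum of every directional derivative of $f$ is nonincreasing. Therefore $\nabla f$ stays in $Q_{1/10}$ for as long as it stays in $Q_a$, and by continuity it never leaves $Q_{1/10}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cameron} S. Cameron. Global well-posedness for the two-dimensional Muskat problem with slope less than 1. \emph{Anal. PDE} 12 (2019), 997--1022.

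\bibitem{Cameron3D} S. Cameron. Global wellposedness for the 3D Muskat problem with medium size slope. arXiv:2002.00508.

\bibitem{Turning} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012), 909--948.

\bibitem{CT} J. M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem{CCGRS} P. Constantin, D. C\'ordoba, F. Gancedo, L. Rodr\'iguez-Piazza, and R. M. Strain. On the Muskat problem: global in time results in 2D and 3D. \emph{Amer. J. Math.} 138 (2016), 1455--1494.

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo, and R. M. Strain. On the global existence for the Muskat problem. \emph{J. Eur. Math. Soc.} 15 (2013), 201--227.

\bibitem{CGSV} P. Constantin, F. Gancedo, R. Shvydkoy, and V. Vicol. Global regularity for 2D Muskat equations with finite slope. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1041--1074.

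\bibitem{CG} D. C\'ordoba and F. Gancedo. Contour dynamics of incompressible 3-D fluids in a porous medium with different densities. \emph{Comm. Math. Phys.} 273 (2007), 445--471.

\bibitem{Shift} D. C\'ordoba, J. G\'omez-Serrano, and A. Zlato\v s. A note on stability shifting for the Muskat problem. \emph{Philos. Trans. Roy. Soc. A} 373 (2015), 20140278.

\bibitem{DLL} F. Deng, Z. Lei, and F. Lin. On the two-dimensional Muskat problem with monotone large initial data. \emph{Comm. Pure Appl. Math.} 70 (2017), 1115--1145.

\bibitem{DR} J. Duchon and R. Robert. Global vortex sheet solutions of Euler equations in the plane. \emph{J. Differential Equations} 73 (1988), 215--224.

\bibitem{GL} F. Gancedo and O. Lazar. Global well-posedness for the three dimensional Muskat problem in the critical Sobolev space. \emph{Arch. Ration. Mech. Anal.} 246 (2022), 141--207.

\bibitem{Muskat} M. Muskat. Two fluid systems in porous media. The encroachment of water into an oil sand. \emph{Physics} 5 (1934), 250--264.

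\bibitem{Large} Y. Xu, S. Cameron, K. Chen, R. Hu, and Q.-H. Nguyen. The Muskat problem with a large slope. arXiv:2411.01501.

\end{thebibliography}

\end{document}
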